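# 𝔸¹-contractibility of Koras–Russell threefolds of the second and third kind

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all Koras–Russell threefolds of the second kind are $\mathbb A^1$-contractible, and that every Koras–Russell threefold becomes contractible after two simplicial suspensions. We also determine exactly which complex Koras–Russell threefolds $x+x^dy^a=z^b-t^c$ are $\mathbb A^1$-contractible. This gives $\mathbb A^1$-contractible affine threefolds that admit no nontrivial $\mathbb G_a$-action and whose cylinders are not $\mathbb A^4$.

## 1. Introduction

The Koras–Russell threefolds [KR] are smooth, topologically contractible complex affine threefolds with a hyperbolic $\mathbb G_m$-action, not isomorphic to $\mathbb A^3$. Those with a nontrivial $\mathbb G_a$-action are of the first or second kind [KML]. The others are said to be of the third kind.

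Up to rescaling the coordinates, the second kind consists of the threefolds
$$X:\ (x^m-t^s)^dz=x-y^r,\qquad d\ge1,\quad m,r,s\ge 2,\quad \gcd(s,mr)=1.$$
We also consider the family of [KR, Example 7.6(2)],
$$Y:\ x+x^dy^a=z^b-t^c,\qquad a\ge1,\quad b,c,d\ge2,\quad \gcd(b,c)=\gcd(a,(d-1)bc)=1.$$
For $a=1$ this is the first kind. For $a\geq2$ it is of the third kind (see §7.3). Both $X$ and $Y$ are defined over any field $k$ of characteristic zero.

### Previous results

* Hoyois, Krishna and Østvær [HKØ] proved that the first and second kinds become contractible after finitely many $\mathbb P^1$-suspensions.
* Dubouloz and Fasel [DF] proved that the first kind is $\mathbb A^1$-contractible. Their method has been extended to deformations [DPØ], to higher dimensions [DG], and to other base fields and base schemes [Ma]. The second kind is left open in [DF], [DPØ] and [Ma].
* Syed [Sy] proved that the positive-codimension Chow groups of $Y$ vanish, and likewise its Chow–Witt groups when $a$ is odd. Liu and Roy [LR] proved that vector bundles on all Koras–Russell threefolds are trivial. Both papers leave open whether the third kind is stably contractible.
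* For large exponents $Y$ has non-negative logarithmic Kodaira dimension [KR, Proposition 6.5]. This is known to rule out $\mathbb A^1$-connectedness (see [CR] for surfaces, and the introduction of [LR] in general).

### New results

**Theorem A.** *Over any field of characteristic zero, every Koras–Russell threefold $X$ of the second kind is $\mathbb A^1$-contractible.*

**Theorem B.** *Over $\mathbb C$, the threefold $Y$ is $\mathbb A^1$-contractible if and only if*
$$\frac1{\min(a,d)}+\frac1b+\frac1c>1. \tag{1}$$
*If (1) fails, then $Y$ is not $\mathbb A^1$-connected.*

Over $\mathbb C$, the theorem of Dubouloz and Fasel is the case $a=1$.

**Theorem C.** *For every complex Koras–Russell threefold $V$, of any kind, $S^2\wedge V$ is $\mathbb A^1$-contractible. In particular $V$ is stably contractible and has the motive of a point.*

**Corollary D.** *If $a\ge2$ and (1) holds, then the complex threefold $Y$ is $\mathbb A^1$-contractible, has no nontrivial $\mathbb G_a$-action, and satisfies $Y\times\mathbb A^1\not\cong\mathbb A^4$. An example is $x+x^2y^3=z^2-t^5$.*

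We do not determine the unstable homotopy type of the third-kind threefolds outside the family $Y$.

The proof treats abelian cohomology (§3), nonabelian torsors (§4) and connectedness (§§5–7) separately. It does not use the contractibility theorems of [HKØ] or [DF].

## 2. Background

We work in the $\mathbb A^1$-homotopy category [MV] over a field $k$ of characteristic zero. Sheaves, torsors and cohomology refer to the Nisnevich topology. The letter $G$ denotes a strongly $\mathbb A^1$-invariant sheaf of groups, and $M$ denotes a strictly $\mathbb A^1$-invariant sheaf of abelian groups.

We use the following results of Morel. Statement (M3) is [Mo1, Lemma 3.3.6], and the others are in [Mo2, Chapters 2, 3, 5–7].

* **(M1)** For a pointed space, $\pi_1^{\mathbb A^1}$ is strongly $\mathbb A^1$-invariant and $\pi_n^{\mathbb A^1}$ is strictly $\mathbb A^1$-invariant for $n\ge2$. The spaces $BG$ and $K(M,n)$ are $\mathbb A^1$-local. A double suspension is $\mathbb A^1$-simply connected.
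* **(M2)** On a smooth variety, sections of $G$ extend uniquely across closed subsets of codimension at least 2.
* **(M3)** A space is $\mathbb A^1$-connected if its $\pi_0^{\mathbb A^1}$ is a point on all finitely generated extensions of $k$.
* **(M4)** The space $\mathbb A^2\setminus0\simeq S^1\wedge\mathbb G_m^{\wedge2}$ has $\pi_1^{\mathbb A^1}$ equal to the strictly $\mathbb A^1$-invariant sheaf $\mathbf K=\mathbf K_2^{MW}$. Thus every pointed map $\mathbb G_m\wedge\mathbb G_m\to G$ factors through a unique homomorphism $\mathbf K\to G$, and $H^1(\mathbb A^2\setminus0,G)$ is $\operatorname{Hom}(\mathbf K,G)$ modulo conjugation. The ring $\operatorname{End}(\mathbf K)=GW(k)$ is commutative.
* **(M5)** We have $H^i(\mathbb G_m\times B,M)=H^i(B,M)\oplus H^i(B,M_{-1})$. For $n\geq1$, the contraction $M_{-n}=\underline{\operatorname{Hom}}(\mathbf K_n^{MW},M)$ is a $GW(k)$-module. The $b$-th power map on any one factor of $\mathbb G_m^{\wedge n}$ acts on it by $b_\epsilon=\sum_{i=0}^{b-1}\langle-1\rangle^i$.

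Since $(b+c)_\epsilon=b_\epsilon+\langle-1\rangle^bc_\epsilon$, Euclid's algorithm shows that $b_\epsilon$ and $c_\epsilon$ generate the unit ideal when $\gcd(b,c)=1$.

We also use a standard consequence of [St, Tag 07M7].

* **(E)** Let $Z$ be a smooth closed subscheme of a smooth affine variety, and let the functions $h_1,\dots,h_n$ give a basis of its conormal bundle. Then $Z$ has an étale neighbourhood $W$ with a retraction $\rho:W\to Z$ such that $(\rho,h_1,\dots,h_n):W\to Z\times\mathbb A^n$ is an étale neighbourhood of $Z\times0$.

Call a smooth variety $V$ *acyclic* if $H^*(V,M)=H^*(k,M)$ for all $M$. Say that $V$ *has property* (T) if all $G$-torsors on $V$ are trivial, for all $G$.

**Lemma 2.1.** *Let $V$ be pointed and acyclic. Then $S^2\wedge V$ is $\mathbb A^1$-contractible. If $V$ is also $\mathbb A^1$-connected and has (T), then $V$ is $\mathbb A^1$-contractible.*

*Proof.* Otherwise the space in question has a first nontrivial homotopy sheaf $\pi_n$, with $n\geq 2$ in the first case and $n\geq1$ in the second. The Postnikov map to $K(\pi_n,n)$ induces the identity on $\pi_n$. By (M1) and the hypotheses, this map is homotopic to a constant map, a contradiction. ∎

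## 3. Cohomology of bicyclic covers

Comparing cyclic covers of coprime degrees by means of a $\mathbb G_m$-action is an idea from [KR], applied to Chow groups in [Sy]. The following version holds with arbitrary coefficients.

**Proposition 3.1.** *Let $V$ be a smooth affine $\mathbb G_m$-variety, and let $f,g$ be semi-invariant functions defining smooth divisors that meet transversally. Let $b,c\ge2$ be coprime. Assume that the weight of $f$ is prime to $b$ and the weight of $g$ is prime to $c$. Put*
$$V_{i,j}=\{z^i=f,\ t^j=g\}\subset V\times\mathbb A^2.$$
*Then for every $M$ the total complex of*
$$R\Gamma(V,M)\to R\Gamma(V_{b,1},M)\oplus R\Gamma(V_{1,c},M)\to R\Gamma(V_{b,c},M)$$
*is acyclic.*

*Proof.* For a locally closed $Z\subset V$, form the same complex with supports in the preimages of $Z$. By localization triangles and noetherian induction, it suffices to show that every nonempty invariant closed subset has a nonempty invariant open subset $Z$ for which this complex is acyclic.

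After inverting a semi-invariant function on $V$, we may assume that $Z$ is closed, smooth and integral, and that each of $f,g$ is either zero or invertible on $Z$. If the action on $Z$ is nontrivial, we may further assume that $\mathcal O(Z)$ has a homogeneous unit $\theta$ of least positive degree. Then
$$\mathcal O(Z)=\mathcal O(B)[\theta^{\pm1}],$$
where $\mathcal O(B)$ is the part of degree zero. The action is nontrivial whenever $f$ or $g$ is invertible on $Z$, because their weights are nonzero.

After shrinking $Z$ again, its conormal bundle has a basis $h_1,\dots,h_n$ containing those of $f,g$ that vanish on $Z$. For a nontrivial action this uses that $k(B)[\theta^{\pm1}]$ is a principal ideal domain.

Let $Z_{i,j}\subset V_{i,j}$ be the reduced preimage of $Z$. It is smooth. We trivialize its conormal bundle by the same functions, with $f$ and $g$ replaced by their roots. Homotopy purity gives
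$$H^l_{Z_{i,j}}(V_{i,j},M)=H^{l-n}(Z_{i,j},M_{-n}).$$

Suppose $f|_Z=0$. Then the covers of degree $b$ induce isomorphisms on the strata. By (E), near the stratum they are pulled back from the $b$-th power map on one coordinate of $\mathbb A^n$. Since $\mathbb A^1/\mathbb G_m\simeq S^1\wedge\mathbb G_m$, they act on cohomology by $b_\epsilon$. The same holds for $g$ and $c_\epsilon$.

Suppose $f$ is invertible on $Z$. Then $f=\theta^pu$ with $u\in\mathcal O(B)^*$ and $p$ prime to $b$. Replace $\theta$ by $\theta u^e$, where $pe\equiv1\pmod b$ and $c\mid e$. Now $f$ is $\theta^p$ times a $b$-th power. If $g$ is invertible, make the corresponding change for $g$; it does not disturb the normalization of $f$. So, when $f$ or $g$ is invertible on $Z$, all four strata are $\mathbb G_m\times B$, and the unramified maps between them are the $b$-th or $c$-th power on $\mathbb G_m$.

By (M5), in each degree our square of cohomology groups is now a direct sum of squares of the following form. The four corners are one group $A$. The horizontal maps are $\alpha$ and the vertical maps are $\beta$, where $\alpha\in\{1,b_\epsilon\}$ and $\beta\in\{1,c_\epsilon\}$. These commuting elements generate the unit ideal, so the Koszul complex $A\to A\oplus A\to A$ is exact. Hence the total complex is acyclic. ∎

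For pairwise coprime $a\geq1$ and $b,c\ge2$, put
$$U_{a,b,c}=\{z^b-t^c=u^a,\ u\ne0\}.$$

**Corollary 3.2.** *The map $u:U_{a,b,c}\to\mathbb G_m$ induces isomorphisms on $H^*(-,M)$. The varieties $X$ and $Y$, and all complex Koras–Russell threefolds, are acyclic.*

*Proof.* For $U_{a,b,c}$, take $V=\operatorname{Spec}k[f,u^{\pm1}]$ with weights $(a,1)$ and $g=f-u^a$. Then $V$, $V_{b,1}$ and $V_{1,c}$ are all $\mathbb A^1\times\mathbb G_m$ over $\mathbb G_m$.

For $Y$, take $V=\operatorname{Spec}k[x,y,f]$ with weights $(a,1-d,a)$ and $g=f-x-x^dy^a$. Both intermediate covers are $\mathbb A^3$.

For $X$, take $V=\operatorname{Spec}k[x,z,f]$ with weights $(1,1-md,m)$ and $g=x-(x^m-f)^dz$. Adjoin $t=f^{1/s}$ and $y=g^{1/r}$. The intermediate covers are $\operatorname{Spec}k[x,z,t]$ and $\operatorname{Spec}k[x^m-f,y,z]$. The curve $f=g=0$ is $x(1-x^{md-1}z)=0$, which is smooth.

Finally, the structure theorem [KR, Theorem 4.1] presents any Koras–Russell threefold as a tricyclic cover of a linear $\mathbb G_m$-space $\mathbb A^3$. The degrees $\alpha_1,\alpha_2,\alpha_3$ are pairwise coprime, and each is prime to the weight of the equation of its branch divisor. The first branch divisor is a coordinate plane. The cover is $\mathbb A^3$ when $\alpha_2=1$ or $\alpha_3=1$ (see also [HKØ, §2]). Apply Proposition 3.1 with $V\cong\mathbb A^3$ the first cyclic cover and $(b,c)=(\alpha_2,\alpha_3)$. Smoothness and transversality of the two divisors follow from smoothness of $V_{b,c}$. ∎

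Together with Lemma 2.1, this proves **Theorem C**.

## 4. Torsors

**Lemma 4.1.** *Let $B\subset\mathbb A^1$ be a nonempty open subset. Then $G^B=G(-\times B)$ is strongly $\mathbb A^1$-invariant, and $H^1(V\times B,G)=H^1(V,G^B)$. In particular, if $V$ has (T), then so does $V\times B$.*

*Proof.* For a field $F\supset k$, a torsor on $B_F$ is generically trivial. Gluing it to a trivial torsor extends it to $\mathbb A^1_F$, so it is trivial. By (M3), the $\mathbb A^1$-local space $\underline{\operatorname{Map}}(B,BG)$ is connected. It is therefore the classifying space of its loop sheaf $G^B$. ∎

For a closed $D\subset V$, let $H^1_D(V,G)$ be the pointed set of isomorphism classes of torsors on $V$ trivialized over $V\setminus D$. By Nisnevich descent, it does not change when $V$ is replaced by an étale neighbourhood of $D$.

The group $G(V\setminus D)$ acts on $H^1_D(V,G)$ by changing the trivialization. The orbits are the classes of torsors that are trivial off $D$. The orbit of the base point $*$ is $G(V\setminus D)/G(V)$.

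Suppose that $D=\{h=0\}$ is a smooth divisor that has (T) and lies in an affine open subset of $V$. Then (E) gives
$$H^1_D(V,G)\cong G(D\times\mathbb G_m)/G(D). \tag{2}$$
This is natural in $G$ and equivariant for $G(\mathbb G_m)$, which acts on the left side through $h$.

**Lemma 4.2.** *In this situation, suppose $D\cong\mathbb G_m$. Then there is $e\in H^1_D(V,\mathbf K)$ such that, for every $G$, each $G(\mathbb G_m)$-orbit in $H^1_D(V,G)$ contains $\gamma_*e$ for some homomorphism $\gamma:\mathbf K\to G$.*

*Proof.* Let $\theta$ be a coordinate on $D$, and represent a class in (2) by $g(\theta,h)$. Multiply on the right by $g(\theta,1)^{-1}$ to arrange $g(\theta,1)=1$. Then multiply on the left by $g(1,h)^{-1}$ to arrange also $g(1,h)=1$. By (M4), $g=\gamma([\theta][h])$ for some $\gamma$. Take for $e$ the class of $[\theta][h]$. ∎

**Proposition 4.3.**

1. *$U_{a,b,c}$ has (T).*
2. *The map $u^*:G(\mathbb G_m)\to G(U_{1,b,c})$ is surjective.*

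*Proof.* (1) Write $U=U_{a,b,c}$ and $D=\{z=0\}\cong\mathbb G_m$. Choose $i,j$ with $aj-bci=1$. On $U\setminus D$, make the invertible monomial substitution
$$z=\theta^aw^{ci},\qquad u=\theta^bw^j,\qquad t=t'w^{bi}.$$
The equation becomes $t'^c=\theta^{ab}(1-w)$. Hence
$$U\setminus D\cong\{(t',\theta)\in\mathbb A^1\times\mathbb G_m:\ t'^c\neq\theta^{ab}\}.$$

This open set and the torus $\{t'\ne0\}$ cover $\mathbb A^1\times\mathbb G_m$. Since $\gcd(c,ab)=1$, their intersection is $\mathbb G_m\times(\mathbb A^1\setminus\{0,1\})$, which has (T). So every torsor on $U\setminus D$ extends to $\mathbb A^1\times\mathbb G_m$ and is therefore trivial.

By Lemma 4.2, every $G$-torsor on $U$ is then induced from a $\mathbf K$-torsor. But $H^1(U,\mathbf K)=H^1(\mathbb G_m,\mathbf K)=0$ by Corollary 3.2.

(2) Now let $U=U_{1,b,c}$ and $V=\mathbb A^2\setminus0$. Then $U=V\setminus D$, where $D=\{u=0\}\cong\mathbb G_m$ and $u=z^b-t^c$. Let $\mathcal E$ be the $\mathbf K$-torsor underlying the class $e$ of Lemma 4.2. Let $\mathcal U$ be the torsor corresponding to $\mathrm{id}_{\mathbf K}$ in (M4), so that $\mathcal E=\psi_*\mathcal U$ for some $\psi\in GW(k)$. By part (1) and Lemma 4.2, we also have $\mathcal U=\psi'_*\mathcal E$ for some $\psi'$. Hence $\psi$ is invertible.

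Let $g\in G(U)$. After multiplying $g$ by an element of $u^*G(\mathbb G_m)$, we have $g\cdot *=\gamma_*e$. The underlying torsor $(\gamma\psi)_*\mathcal U$ is trivial, so $\gamma$ is the trivial homomorphism. Thus $g\cdot *=*$, and $g\in G(V)=G(k)$ by (M2). ∎

**Proposition 4.4.** *The varieties $X$ and $Y$ have (T).*

*Proof for $X$.* As in [DF], we compare $X$ with the plane $\Pi=\{z=0\}=\operatorname{Spec}k[y,t]$ away from the line $L=\{x=y=t=0\}$. Put $f=x^m-t^s$. The open set $\{f\ne0\}\cong U_{1,m,s}\times\mathbb A^1$ has (T). Its complement in $X\setminus L$ is the smooth divisor
$$D=\{y^{mr}=t^s\neq0\}\times\mathbb A^1_z\cong\mathbb G_m\times\mathbb A^1.$$

Let $\theta$ be a Laurent monomial in $y,t$ that gives a coordinate on the first factor. Use $(\theta,z)$ as the retraction in (2). This shows that the restriction
$$H^1_D(X\setminus L,G)\to H^1_{D\cap\Pi}(\Pi\setminus0,G)$$
is a $G(\mathbb G_m)$-equivariant bijection.

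Take a torsor on $X$ and trivialize it on $\{f\neq0\}$. It is trivial on $\Pi$, and $\Pi\cap\{f\ne0\}=U_{1,mr,s}$. By Proposition 4.3(2), its class on the right lies in the $G(\mathbb G_m)$-orbit of $*$. The same then holds on the left, so the torsor is trivial on $X\setminus L$. The trivialization extends over $L$ by (M2).

*Proof for $Y$.* Put $h=x+x^dy^a$. First consider the open set $\{yh\ne0\}$. Since $\gcd(a,d-1)=1$, the torus $\{xy\neq 0\}$ has coordinates $\xi=x^{d-1}y^a$ and $\theta$ with $x=\theta^a\xi^i$. So $h=\theta^aw$, where $w=\xi^i(1+\xi)$ is a unit on $B=\mathbb A^1\setminus\{0,-1\}$. Write $1=ap+bcq$. The functions $(z/w^{cq},\,t/w^{bq},\,\theta w^p,\,\xi)$ identify $\{yh\ne0\}\subset Y$ with $U_{a,b,c}\times B$, which has (T).

Next consider $Y^*=\{y\ne0\}$ and its projection to $S=\operatorname{Spec}k[x,y^{\pm1}]$. The divisor $Z=\{h=0\}\subset S$ is a disjoint union of two copies of $\mathbb G_m$. Pull back the étale neighbourhoods given by (E) along $z^b-t^c:\mathbb A^2\to\mathbb A^1$. This identifies the map $H^1_Z(S,G)\to H^1_{\{h=0\}}(Y^*,G)$ with
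$$G(Z\times\mathbb G_m)/G(Z)\to G(Z\times U_{1,b,c})/G(Z).$$
The latter is surjective by Proposition 4.3(2) applied to $G^{\mathbb G_m}$. So every torsor on $Y^*$ comes from $S$ and is trivial.

Finally $\{y=0\}\cong\mathbb A^2$. By (2), $H^1_{\{y=0\}}(Y,G)=G(\mathbb G_m)/G(k)$ is a single $G(\mathbb G_m)$-orbit. Hence $Y$ has (T). ∎

By Lemma 2.1, each of $X$ and $Y$ is $\mathbb A^1$-contractible as soon as it is $\mathbb A^1$-connected.

## 5. Gluing homotopies

We use homotopies that exist only Nisnevich locally on $\mathbb A^1$. These are essentially the ghost homotopies of Balwe, Hogadi and Sawant [BHS].

Let $(V,o)$ be a pointed smooth irreducible variety and $\mathcal V$ its $\mathbb A^1$-localization. We extend $\mathcal V$ by filtered colimits to ind-smooth $k$-algebras, which include all fields $F\supset k$. The map $V(F)\to\pi_0\mathcal V(F)$ is surjective [MV]. Two points are *equivalent* if they have the same image, and a point is *null* if it is equivalent to $o$. By (M3), $V$ is $\mathbb A^1$-connected if all its points over all fields are null.

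For a closed point $p\in\mathbb A^1_F=\operatorname{Spec}F[\tau]$, write $\mathcal O_p$ for the henselized local ring, $F_p$ for its fraction field, and $F(p)$ for its residue field.

**Lemma 5.1.** *Let $\gamma\in V(F(\tau))$ be regular outside a finite set $\Sigma\subset\mathbb A^1_F$. For each $p\in\Sigma$, let $\gamma_p\in V(\mathcal O_p)$ be equivalent to $\gamma$ over $F_p$. Put $\gamma_p=\gamma$ for $p\notin\Sigma$. Then the points $\gamma_p(p)$, for $p\in\mathbb A^1(F)$, are all equivalent.*

*Proof.* By Nisnevich excision, $\mathcal V(\mathbb A^1_F)$ is the homotopy fibre product of $\mathcal V(\mathbb A^1_F\setminus\Sigma)$ and $\prod_\Sigma\mathcal V(\mathcal O_p)$ over $\prod_\Sigma\mathcal V(F_p)$. So the data glue to a point of $\mathcal V(\mathbb A^1_F)\simeq\mathcal V(F)$. ∎

**Lemma 5.2.** *If all field-valued points of a dense open subset of $V$ are null, then $V$ is $\mathbb A^1$-connected.*

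*Proof.* Let $P\in V(F)$. A general line in étale coordinates at $P$ gives $\gamma_0\in V(\mathcal O_0)$ with $\gamma_0(0)=P$ and with generic point in the given open subset. Apply Lemma 5.1 with $\gamma=o$ and $\Sigma=\{0\}$. ∎

Now let $\mathbb G_m$ act on $V$, fixing $o$. Then translates of null points are null. Call $\gamma\in V(F(\tau))$ *admissible* if, at every closed point $p\in\mathbb A^1_F$, either $\gamma$ is null over $F_p$ or some $F(\tau)^*$-translate of $\gamma$ is regular at $p$.

**Lemma 5.3.** *Let $\gamma$ be admissible and regular at $\tau_0\in F$. Let $\tau_1\in F\setminus\{\tau_0\}$. Suppose that $\gamma$ is null over $F_{\tau_1}$, or that $\gamma$ is regular at $\tau_1$ with null value. Then $\gamma(\tau_0)$ is null.*

*Proof.* Let $\Sigma$ consist of the poles at which $\gamma$ is null, together with $\tau_1$ in the first case. Since $F[\tau]$ is factorial, there is a single $\lambda\in F(\tau)^*$, a unit wherever $\gamma$ is regular, such that $\lambda\cdot\gamma$ is regular outside $\Sigma$. Apply Lemma 5.1 to $\lambda\cdot\gamma$, with $\gamma_p=o$ for $p\in\Sigma$. ∎

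We will use the following standard facts about a henselian valuation ring $O\supset k$ with fraction field $F$ and maximal ideal $\mathfrak m$.

* A unit whose residue is an $n$-th power is an $n$-th power. This applies in particular to the rings $\mathcal O_p$.
* The valuation extends uniquely to each $F(p)$, and the extension is henselian.
* The preimage in $\mathcal O_p$ of the valuation ring of $F(p)$ is a henselian valuation ring with fraction field $F_p$.

## 6. Proof of Theorem A

It remains to show that $X$ is $\mathbb A^1$-connected. Let $o$ be the origin, and let $\mathbb G_m$ act on $(x,y,z,t)$ with weights $(rs,\,s,\,rs(1-md),\,rm)$.

Where $x^m\ne t^s$, the fibres of $(x,t):X\to\mathbb A^2$ are affine lines. So there we may take $y=0$ and specify a point by $(x,t)$.

For $\xi\in F^*$ and $w\in F\setminus\{0,1\}$, let $\langle\xi,w\rangle$ denote a point with
$$x\in\xi F^{*r},\qquad x^m/t^s=w.$$
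Since $\gcd(mr,s)=1$, such a point exists and is unique up to $F^*$-translation. By Lemma 5.2, it suffices to show that all these points are null.

If $\xi$ is an $r$-th power, we can move $y$ so that $y^r=x$. The point then lies in the plane $z=0$, which contains $o$. Therefore:

$(\ast)$ *If $\xi$ is an $r$-th power, then $\langle\xi,w\rangle$ is null.*

For $\xi,w\in F(\tau)$, the point $\langle\xi,w\rangle$ has a translate regular at $p$ in each of the following cases:

* (i) $\xi$, $w$ and $w-1$ are units at $p$;
* (ii) $\operatorname{ord}_p\xi=1$ and $\operatorname{ord}_pw=m$;
* (iii) $\operatorname{ord}_p\xi=0$ and $\operatorname{ord}_pw=-s$.

Indeed, we can choose $(x,t)$ with orders $(0,0)$, $(1,0)$ and $(0,1)$ respectively, and then $x^m-t^s$ is a unit.

**Step 1.** *Let $F$ be henselian for a discrete valuation $\operatorname{val}$ that is trivial on $k$. If $\operatorname{val}(w_0)>0$, then $\langle\xi_0,w_0\rangle$ is null for every $\xi_0\in F^*$.*

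After multiplying $\xi_0$ by an $r$-th power, assume $\operatorname{val}(\xi_0)<0$. Then $\kappa=w_0(1-1/\xi_0)^m$ has positive valuation. Consider
$$\gamma=\langle\tau,w\rangle,\qquad w=\kappa\left(\frac{\tau}{\tau-1}\right)^m .$$
At $\tau=0$ we are in case (ii). At $\tau=1$, $\gamma$ is null by $(\ast)$.

At a zero $p$ of $w-1$, we have $(1-1/\tau)^m=\kappa$ in $F(p)$. So $\tau$ has residue $1$ for the valuation of $F(p)$. It is therefore an $r$-th power in $F(p)$, hence in $F_p$, and $\gamma$ is null over $F_p$ by $(\ast)$.

At all other points, case (i) holds. By Lemma 5.3 with $\tau_1=1$, the value $\langle\xi_0,w_0\rangle$ at $\tau=\xi_0$ is null.

**Step 2.** *Over any field $F\supset k$, every $\langle\xi_0,w_0\rangle$ is null.*

By $(\ast)$ we may assume $\xi_0\ne1$. Since $\gcd(r,s)=1$, we can write $1-w_0=\alpha^r/\beta^s$ with $\alpha,\beta\in F^*$. Choose polynomials $l_1,l_2$ of degree at most 1 with
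$$l_1(0)=l_2(0)=1,\qquad l_1(\xi_0)=\alpha,\qquad l_2(\xi_0)=\beta.$$
Put
$$\gamma=\langle\tau,w\rangle,\qquad w=1-\frac{l_1^r-\alpha^r\tau}{(1-\tau)\,l_2^s}.$$
Then $w(0)=0$ and $w(\xi_0)=w_0$.

At each zero $p$ of $w$, including $\tau=0$, the point $\gamma$ is null by Step 1 applied to $F_p$. At $\tau=1$ and at the zeros of $l_1^r-\alpha^r\tau$, the value of $\tau$ is a nonzero $r$-th power, so $(\ast)$ applies over $F_p$. At a remaining zero of $l_2$, case (iii) holds. Everywhere else, case (i) holds.

Lemma 5.3 with $\tau_1=1$ shows that $\langle\xi_0,w_0\rangle$ is null. This proves Theorem A. ∎

## 7. Proofs of Theorem B and Corollary D

In this section $k=\mathbb C$. Put
$$f=z^b-t^c,\qquad e=\min(a,d),\qquad N=(d-1)bc,\qquad n=aN.$$
Let $\mathbb G_m$ act on $Y$ with weights $(abc,-N,ac,ab)$, and let $o$ be the origin.

### 7.1. Connectedness when (1) holds

Put $\phi=y$ if $d\le a$, and $\phi=x$ if $a<d$. The smooth surface $S=\{\phi=1\}\subset Y$ has equation $x+x^d=f$ or $1+y^a=f$, respectively.

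**Step 1.** *The surface $S$ contains $\mathbb A^2$ as a dense open subset. Every point of $Y$ at which $\phi$ is a nonzero $n$-th power is null.*

If $e=1$, then $S\cong\mathbb A^2$. Otherwise, by (1), the triple $(e,b,c)$ is a permutation of some $(2,2,l)$, or of $(2,3,l)$ with $l\in\{3,4,5\}$.

In the first case, $S\cong\{UV=p(T)\}$, where $p$ has simple roots. If $T_0$ is a root, then $U$ and $(T-T_0)/U$ are coordinates on an open copy of $\mathbb A^2$.

In the second case, $S\cong\{Z^2=A(T)+B(W)\}$ with $\deg A=3$ and $\deg B=l$. This is the complement of an anticanonical curve $\Delta$ in a smooth del Pezzo surface, as follows.

* For $l=3$, take the closure in $\mathbb P^3$. Then $\Delta$ consists of three concurrent lines.
* For $l=4$, write $B=C^2+L$ with $\deg L\le1$, and put $U=Z-C$. The equation becomes the cubic $U^2+2UC(W)=A(T)+L(W)$. In its closure in $\mathbb P^3$, the curve $\Delta$ is a cuspidal cubic.
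* For $l=5$, take the sextic closure in $\mathbb P(1,1,2,3)$. Then $\Delta$ is irreducible and cuspidal.

If $H$ is the homogenizing variable, the monomials $Z^2H$, $U^2H$ and $W^5H$ respectively show that the closure is smooth at the singular point of $\Delta$.

Contract disjoint $(-1)$-curves to obtain $\mathbb P^2$, including one of the three lines of $\Delta$ when $l=3$. Each contracted curve not contained in $\Delta$ meets $\Delta$ transversally at one smooth point. The image of $\Delta$ is either a cuspidal cubic or a smooth conic together with a tangent line.

Remove the cuspidal tangent, or that tangent line. In the remaining $\mathbb A^2$ the curve is the graph of a polynomial. It contains all the blown-up points lying in this $\mathbb A^2$, and there is at least one such point, by comparison of self-intersections. Choose coordinates $(\xi,\eta)$ in which the curve is $\eta=0$ and the origin is blown up. The chart $(\xi/\eta,\eta)$ is then an open $\mathbb A^2$ in $S$.

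By Lemma 5.2, $S$ is $\mathbb A^1$-connected. It meets the $y$-axis or the plane $y=0$, so all its points are null in $Y$. The weight of $\phi$ divides $n$, so a point at which $\phi$ is a nonzero $n$-th power is a translate of a point of $S$. This proves Step 1.

**An auxiliary variety.** Let
$$\widehat Y=\{x+vx^du^a=f\},$$
with coordinates $(x,u,z,t,v)$. Choose $i,j$ with $Ni+aj=1$, and define
$$\ell:\widehat Y\setminus\{v=0\}\to Y,\qquad \ell(x,u,z,t,v)=(v^{bci}x,\ v^ju,\ v^{ci}z,\ v^{bi}t).$$
Call a point of $\widehat Y$ with $v\ne0$ *null* if its image under $\ell$ is null. Replacing a point by
$$(\mu^{bc}x,\,u,\,\mu^cz,\,\mu^bt,\,\mu^{-N}v)\qquad\text{or}\qquad(x,\,\nu u,\,z,\,t,\,\nu^{-a}v) \tag{3}$$
translates its image by $\mu^j$ or $\nu^{-i}$. So these operations preserve nullity.

Let $Y_1=\{u=1\}\subset\widehat Y$, with coordinates $(x,z,t,v)$. It is a threefold of the first kind. By (3), a point $(x,y,z,t)\in Y$ with $y\ne0$ is null if and only if $(x,z,t,y^a)\in Y_1$ is null. By Step 1:

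$(\ast\ast)$ *A point of $Y_1$ at which $x$ and $v$ are nonzero $n$-th powers is null.*

We will show that all points of $Y_1$ close to $v=0$ are null. This will let us use affine lines in $Y_1$ as homotopies in $Y$.

**Step 2.** *There is $q=(x_1,z_1,t_1,0)\in Y_1(\mathbb C)$, with $x_1\ne0$, that has the following property. For every henselian valuation ring $O\supset\mathbb C$, every $Q\in Y_1(O)$ that reduces to $q$ and has $v\ne0$ is null over the fraction field of $O$.*

We use the theorem of Tian and Zong [TZ]: an isotrivial family of smooth projective rationally connected varieties over a complex curve satisfies weak approximation at all places.

Let $Z\subset\widehat Y$ be $\{u=1\}$ if $\phi=y$, and $\{x=1\}$ if $\phi=x$. View $Z$ as a family of surfaces over the $v$-line. It is smooth along its fibre $Z_0$ over $0$, which is $\mathbb A^2$ or $\{f=1\}\times\mathbb A^1$, respectively.

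With $h=j$ or $h=bci$ respectively, the map $(\ell,v)$ identifies $Z\setminus Z_0$ with
$$\{(P,v)\in Y\times\mathbb G_m:\ \phi(P)=v^h\}.$$
So the generic fibre of $Z$ is a twist of $S$ by an action of the $n$-th roots of unity. Twisting an equivariant smooth compactification of the rational surface $S$ gives an isotrivial projective family. Hence the generic fibre of $Z$ satisfies weak approximation.

Choose $m>0$ with $m\equiv-h\pmod n$. Let $\delta\in Y(\mathbb C[[1/v]])$ be
$$(0,v^{-m},0,0)\quad\text{if }\phi=y,\qquad (v^{-m},0,(1+v^{-m})^{1/b},1)\quad\text{if }\phi=x.$$
There is a power $\lambda$ of $v$ with $\phi(\lambda^{-1}\cdot\delta)=v^h$. So the condition "$\lambda\cdot\ell(\sigma)$ is regular at $v=\infty$" defines a nonempty open set of $\mathbb C((1/v))$-points $\sigma$ of the generic fibre. By weak approximation at $0$ and $\infty$, every point of $Z_0(\mathbb C)$ equals $\sigma(0)$ for some rational section $\sigma$ satisfying this condition.

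Write such a section as $(A_1/B,A_2/B,A_3/B)$, with $B\in\mathbb C[v]$ monic and $B(0)\ne0$. The condition at $\infty$ consists of upper bounds on the numbers $\deg A_l-\deg B$. So for each value of $\deg B$ these tuples form a scheme of finite type.

Since $\mathbb C$ is uncountable, one of these countably many schemes dominates $Z_0$ under $\sigma\mapsto\sigma(0)$. By generic smoothness, it contains a smooth locally closed subvariety $\mathcal M$ on which this map is smooth, with image in $\{xu\neq0\}$. Fix $\sigma_0\in\mathcal M(\mathbb C)$, write $\sigma_0(0)=(x_1,u_1,z_1,t_1,0)$, and put $q=(x_1,z_1,t_1,0)$. The evaluation map $(\sigma,v)\mapsto\sigma(v)\in Z$ is smooth at $(\sigma_0,0)$.

Let $Q$ be as in the statement, and let $F$ be the fraction field of $O$. We may assume that $Q$ lies in $Z(O)$ and reduces to $\sigma_0(0)$. This is automatic if $\phi=y$. If $\phi=x$, then $x_1=1$, and we apply (3) with $\mu\equiv1$, $\mu^{bc}=1/x$ and $\nu=u_1$.

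By Hensel's lemma, $Q=\sigma(v_0)$ for some $\sigma\in\mathcal M(O)$ reducing to $\sigma_0$ and some nonzero $v_0\in\mathfrak m$. Consider
$$\gamma=\ell(\sigma(1/\tau))\in Y(F(\tau)).$$
It has a regular translate at $\tau=0$. At any other pole $p$, the value of $v=1/\tau$ in $F(p)$ is a root of the monic polynomial $B\in O[v]$. The reduction of $B$ has all its roots in $\mathbb C^*$. So $v$ is an $n$-th power in $F(p)$, hence in $F_p$. Since $\phi(\gamma)=v^h$, Step 1 shows that $\gamma$ is null over $F_p$.

Likewise $\gamma$ is null at $\tau=1$. By Lemma 5.3, $\gamma(1/v_0)=\ell(Q)$ is null.

**Step 3.** *For every henselian valuation ring $O\supset\mathbb C$, every $Q=(x_0,z_0,t_0,v_0)\in Y_1(O)$ with $0\ne v_0\in\mathfrak m$ is null.*

Let $(z(\tau),t(\tau))$ be the linear path over $O$ from $(z_0,t_0)$ at $\tau=0$ to $(z_1,t_1)$ at $\tau=1$. Write $f(\tau)=z(\tau)^b-t(\tau)^c$, so that $f(1)=x_1\in\mathbb C^*$. Fix an integer $g>(d-1)\deg f(\tau)$. For $\varepsilon\in\mathfrak m$, put
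$$R=1+\frac{\varepsilon f^{d-1}}{(1-\tau)^g},\qquad x=\frac f{R^n},\qquad v=\frac{\varepsilon\,R^{n(d-1)}(1+R+\dots+R^{n-1})}{(1-\tau)^g}.$$
Then $vx^{d-1}=R^n-1$, so $x+vx^d=f$. Thus $\Gamma=(x,z,t,v)$ is a rational curve in $Y_1$.

The value $v(0)$ is a polynomial in $\varepsilon$ over $O$ of the form $n\varepsilon+\varepsilon^2(\cdots)$. By Hensel's lemma, we can choose $\varepsilon\in\mathfrak m\setminus\{0\}$ with $v(0)=v_0$. The equation $x+v_0x^d=f(0)$ has only one solution in $O$, so $\Gamma(0)=Q$.

The curve $\ell(\Gamma)$ is regular except at $\tau=1$ and at points $p$ where $R$ takes a value $\rho$, with $\rho=0$ or $\rho^n=1\neq\rho$. At a point of the second type,
$$(\rho-1)(1-\tau)^g=\varepsilon f^{d-1}\quad\text{in }F(p).$$
By the choice of $g$, the element $\tau\in F(p)$ is then integral over $O$, with residue $1$. So at all exceptional points, $(z,t,f)$ reduces to $(z_1,t_1,x_1)$. In particular $f$ is an $n$-th power in $F_p$. There are two cases.

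* Suppose $R$ has a zero or a pole at $p$; this includes $\tau=1$. Then $R^n-1$ is an $n$-th power in $F_p$. Hence so are $x$ and $v$, and $\Gamma$ is null over $F_p$ by $(\ast\ast)$.
* Suppose $R(p)$ is a nontrivial $n$-th root of unity. Then $\Gamma$ is regular at $p$, with $v(p)=0$ and $x(p)=f(p)$. Let $O'\subset\mathcal O_p$ be the preimage of the valuation ring of $F(p)$. Then $\Gamma\in Y_1(O')$ reduces to $q$, so $\Gamma$ is null over $F_p$ by Step 2.

By Lemma 5.3 with $\tau_0=0$ and $\tau_1=1$, the point $Q$ is null.

**Step 4.** *$Y$ is $\mathbb A^1$-connected.*

Let $F\supset\mathbb C$ be a field, and let $\Gamma:\mathbb A^1_F\to Y_1$ be a morphism on which $v$ is not identically zero. By Step 3 applied to the rings $\mathcal O_p$, the curve $\ell(\Gamma)$ is admissible. So if one value of $\Gamma$ with $v\ne0$ is null, then all such values are null.

Choose $\zeta(x)\in\mathbb C[x]$ with $\zeta^b\equiv1+x\pmod{x^d}$. Then $\omega=(\zeta^b-1-x)/x^d$ is a nonzero polynomial, and
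$$\Gamma_0(x)=(x,\zeta(x),1,\omega(x))$$
is a polynomial curve in $Y_1$. Its general complex point is null by $(\ast\ast)$.

Let $(x,y,z,t)\in Y(F)$ satisfy $xy\,\omega(x)\neq0$. The fibre of $Y_1$ over this value of $x$ is an affine plane. So a line joins $(x,z,t,y^a)$ to $\Gamma_0(x)$, and the given point is null. Lemma 5.2 finishes Step 4.

With Corollary 3.2, Proposition 4.4 and Lemma 2.1, this shows that $Y$ is $\mathbb A^1$-contractible when (1) holds.

### 7.2. The converse

Assume $1/e+1/b+1/c\le1$. We claim that every dominant morphism $T\times\mathbb A^1\to Y$, with $T$ smooth and connected, factors through $T$. The proof is a Wronskian argument of Mason–Stothers type.

The functions $A_0=x$, $A_1=x^dy^a$, $A_2=-z^b$ and $A_3=t^c$ sum to zero on $Y$. Consider the nonzero form
$$\Omega=A_0\,dA_1\wedge dA_2+A_1\,dA_2\wedge dA_0+A_2\,dA_0\wedge dA_1=A_0^3\,d(A_1/A_0)\wedge d(A_2/A_0).$$
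Up to sign, any three of the $A_l$ give the same form. Direct expansion shows that $\Omega$ is divisible by $x^dy^{a-1}$ and by $z^{b-1}$. Using $A_3$ in place of $A_2$ shows that it is divisible by $t^{c-1}$. The divisors of $xy$, $z$ and $t$ on the smooth variety $Y$ have pairwise no common component. So $\Omega$ is divisible by $x^dy^{a-1}z^{b-1}t^{c-1}$.

A dominant morphism gives nonzero polynomials $x,y,z,t\in K[\tau]$, where $K=\mathbb C(T)$. If they are not all constant, then $A_1/A_0$ or $A_2/A_0$ is nonconstant in $\tau$. By dominance, there is then a derivation $\partial$ of $K/\mathbb C$ with $W=\Omega(\partial_\tau,\partial)\neq0$.

Let $D=\max_l\deg A_l$. Computing $W$ with an $A_l$ of maximal degree omitted gives $\deg W\le\sum_l\deg A_l-D-1$. Comparing with the divisibility above, we get
$$D+1\le\deg x+\deg y+\deg z+\deg t\le D\left(\frac1e+\frac1b+\frac1c\right)\le D.$$
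This contradiction proves the claim.

We finish with a short proof of the known fact that such a variety is not $\mathbb A^1$-connected. For connected smooth $T$, put
$$\mathcal F(T)=\{\text{dominant morphisms }T\to Y\}\sqcup\{*\}.$$
Restriction is composition, with non-dominant composites sent to $*$. Étale pullback preserves both dominance and non-dominance, so $\mathcal F$ defines a Nisnevich sheaf of sets. By the claim it is $\mathbb A^1$-invariant. The natural map $Y\to\mathcal F$ therefore factors through $\pi_0^{\mathbb A^1}(Y)$. It separates $\mathrm{id}_Y$ from a constant map, so $Y$ is not $\mathbb A^1$-connected. This completes the proof of Theorem B. ∎

### 7.3. Proof of Corollary D

Let $a\ge2$. Filter $\mathbb C[Y]$ by giving $x,y,z,t$ the degrees $bc,\ bc,\ (d+a)c,\ (d+a)b$. The associated graded ring is
$$\mathbb C[x,y,z,t]/(x^dy^a-z^b+t^c).$$
This trinomial ring is factorial, since $\gcd(a,d)$, $b$ and $c$ are pairwise coprime. All its exponents are at least 2, so by [Ar, Theorem 1] it has no nonzero locally nilpotent derivation. The leading part of a nonzero locally nilpotent derivation of $\mathbb C[Y]$ would be one. Hence $Y$ has no nontrivial $\mathbb G_a$-action.

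By a theorem of Makar-Limanov (see [CM]), it follows that every locally nilpotent derivation of $\mathbb C[Y][w]$ annihilates $\mathbb C[Y]$. On $\mathbb A^4$, only the constants are annihilated by all such derivations. Thus $Y\times\mathbb A^1\not\cong\mathbb A^4$. Contractibility under (1) is Theorem B. ∎
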